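\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd,bm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\eps{\varepsilon}
\newcommand\spt{\operatorname{spt}}
\newcommand\sing{\operatorname{Sing}}
\newcommand\reg{\operatorname{Reg}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\Dir{\operatorname{Dir}}
\newcommand\Id{\mathrm{Id}}
\newcommand\Err{\mathrm{Err}}
\newcommand\res{\mathbin{\llcorner}}
\newcommand\bB{\mathbf B}
\newcommand\bC{\mathbf C}
\newcommand\bG{\mathbf G}
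\newcommand\bH{\mathbf H}
\newcommand\bI{\mathbf I}
\newcommand\bJ{\mathbf J}
\newcommand\be{\mathbf e}
\newcommand\bh{\mathbf h}
\newcommand\bs{\mathbf s}
\newcommand\p{\mathbf p}
\newcommand\mass{\mathbf M}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cJ{\mathcal J}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cur[1]{\llbracket #1\rrbracket}

\title[Regularity without center manifold]{Regularity of area minimizing currents\\ without center manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q15, 49N60, 49Q05}
\keywords{Area minimizing currents, singular set, frequency function}

\begin{document}

\begin{abstract}
We give a short proof of Almgren's theorem: the interior singular set of an $m$-dimensional area minimizing integral current in a $C^{3,\eps}$ submanifold has Hausdorff dimension at most $m-2$. The theorem is deduced directly from the linear theory of Dir-minimizing multiple valued functions. The current is compared only with classical minimal graphs, and neither a center manifold nor Almgren's strong approximation theorem is needed.
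\end{abstract}

\maketitle

\section{Introduction}

This note contains a new proof of Almgren's dimension bound \cite{Alm}, in the generality reached by De Lellis and Spadaro in \cite{DS3,DS4,DS5}.

\begin{assumption}\label{a:main}
Let $\eps\in]0,1[$, let $m,n\geq1$ and $l\geq 0$ be integers, and set $N:=m+n+l$.
\begin{itemize}
\item[(M)] $\Sigma\subset\R^N$ is an embedded $C^{3,\eps}$ submanifold of dimension $m+n$.
\item[(C)] $T$ is an $m$-dimensional integral current, compactly supported in $\Sigma$, which minimizes area in $\Sigma$.
\end{itemize}
\end{assumption}

\begin{definition}
A point of $\spt(T)$ belongs to $\reg(T)$ if $\spt(T)$ is a $C^{3,\eps}$ submanifold in a neighborhood of it. We set $\sing(T):=\spt(T)\setminus(\spt(\partial T)\cup\reg(T))$.
\end{definition}

\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, $\dim_H(\sing(T))\leq m-2$.
\end{theorem}

The proofs in \cite{Alm} and \cite{DS3,DS4,DS5} pass from the linear theory to Theorem \ref{t:main} in three long stages: a Lipschitz approximation with superlinear error, the construction of center manifolds and of normal approximations over them, and a frequency analysis along a sequence of such manifolds. Krummel and Wickramasekera \cite{KW1,KW3,KW4} have simplified this scheme by means of their planar frequency function, but they still need a center manifold at branch points with quadratic decay. We know of no earlier proof which avoids it. Here all three stages are replaced, and no result of \cite{DS3,DS4,DS5} is used.

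For $m=1$ it is classical that $\sing(T)$ is empty. We therefore take $m\geq2$ and aim at disproving the following.

\begin{assumption}[Contradiction]\label{a:contra}
$T$ is as in Assumption \ref{a:main} and $\dim_H(\sing(T))>m-2$.
\end{assumption}

The argument has four steps.

\subsection{Higher integrability}
Suppose that $T$ lies within distance $h$ of a minimal graph $M$, and let $\theta$ be the tilt of $T$ relative to $M$. Then $\int\theta^2$ is of order $h^2$, whereas $\int\theta^3$ is of order $h^{2+\gamma}$ (Sections \ref{s:height} and \ref{s:gehring}). The gain comes from Gehring's argument, carried out on the measure $\|T\|$ itself. It makes all cubic terms in the first variation negligible.

\subsection{Centering}
By solving one Dirichlet problem we correct $M$ to a minimal graph which agrees with the average of the sheets of $T$ up to $h^{1+\gamma}$ (Section \ref{s:center}).

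\subsection{Blow-up}
At a scale where the points of top density form a large set, the blow-up of $T$ relative to the centered graph must vanish. The height therefore improves by an arbitrarily large factor (Section \ref{s:blowup}). Under Assumption \ref{a:contra} this happens, at some singular point, for a positive proportion of the scales. At that point $T$ is approximated to infinite order by minimal graphs, which vary with the scale (Section \ref{s:end}).

\subsection{Unique continuation}
We show that such a point is regular (Section \ref{s:freq}). The frequency function we use measures the spread of the sheets and is defined in terms of $T$ \emph{alone}. A centered graph serves only to estimate its derivative at one radius. Graphs belonging to different radii are never glued or compared, and this is why no center manifold appears.

\subsection{Results used}
Besides Schauder theory \cite{GMa} and the basic theory of currents \cite{Fed,Sim} (slicing, compactness, constancy, isoperimetric inequality, monotonicity), we use the following. As in \cite{DS1}, $(\cA_Q,\cG)$ is the space of unordered $Q$-tuples of points of $\R^n$, and $\bm\eta$ is their mean.
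\begin{itemize}
\item[(F1)] In a tangent cone to $T$, the points whose density is at least that of the vertex form a linear subspace. If its dimension exceeds $m-2$, the cone is an integer multiple of a plane. Outside a set of dimension at most $m-2$, each point of $\spt(T)\setminus\spt(\partial T)$ has such a flat tangent cone \cite[\S35]{Sim}, \cite{Wh}.
\item[(F2)] There are a biLipschitz embedding $\bm\xi$ of $\cA_Q$ in a Euclidean space and a Lipschitz retraction $\bm\rho$ onto its image \cite[Theorem 2.1]{DS1}. Thus Lipschitz extension, Lipschitz truncation and Rellich's theorem hold for $Q$-valued maps. The graph $\bG_f$ of a Lipschitz $Q$-valued map is an integer rectifiable current with no boundary over the interior of the domain, and its mass is given by the area formula \cite{DS2}.
\item[(F3)] A Dir-minimizing $Q$-valued map $f$ on an open ball of $\R^m$ is continuous. Either $f=Q\cur{\bm\eta\circ f}$ everywhere, or the set where this equality holds has dimension at most $m-2$ \cite[Theorem 0.9 and Proposition 3.22]{DS1}.
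\end{itemize}

\subsection{Sources of the ideas}
Brena, De Lellis and Franceschini \cite{BDF} proved fast decay towards classical minimal surfaces for stationary varifolds, at points where the top density has nearly full measure, by correcting the averaged graph. This is the closest antecedent of Sections \ref{s:center} and \ref{s:blowup}. The preprints \cite{OA1,OA2}, also on stationary varifolds, fit centered minimal graphs and then glue them into one reference manifold. The Euclidean version of the computation in Lemma \ref{l:inner} is \cite[Lemma 2.2]{OA1}. Brena and Decio \cite{BD} proved unique continuation for a minimizing current with infinite order of contact with one \emph{fixed} minimal surface.

Lemmas \ref{l:lip} and \ref{l:comp} are versions of the elementary first steps of \cite{DS3}, which rest on the $BV$ estimate of \cite{AK,JS}. Higher integrability of the excess is also the theme of \cite{DS3}, where it is reached by a longer route. Our capacitary argument adapts that of \cite{DS5}. The frequency function is Almgren's, and a version defined directly on the current appears in \cite{KW1}. We use it with the correcting factor of Garofalo and Lin \cite{GL} and the polynomial weights of Kukavica \cite{Kuk}.

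\section{Height and excess relative to a minimal graph}\label{s:height}

Points of $\R^N$ are written $q=(x,y,y')\in\R^m\times\R^n\times\R^l$, and $\pi(q):=x$. We identify $\R^m$ with $\R^m\times\{0\}$. Open balls are denoted by $B_r(x)$ in $\R^m$ and by $\bB_r(q)$ in the ambient space, and $\bC_r(x):=\pi^{-1}(B_r(x))$. Centers at the origin are omitted.

Fix an integer $Q\geq1$ and a number $\Lambda$. The positive constants $C,c,\gamma,\kappa_0$ depend only on $m,n,l,\eps,Q,\Lambda$, and $\gamma,\kappa_0\leq\frac12$ are taken as small as needed.

\begin{assumption}\label{a:flat}
We have $0<r\leq8$, $\kappa\leq2\kappa_0$, $h>0$ and the following.
\begin{itemize}
\item[(a)] $\Sigma$ is the graph of $\Psi:\{|x|<10,\,|y|<10\}\to\R^l$, with $\|\Psi\|_{C^{3,\eps}}\leq\kappa$.
\item[(b)] $T$ is an integer rectifiable current in $\bC_r$, with no boundary there, supported in $\Sigma\cap\{|y|\leq1\}$ and area minimizing in $\Sigma$. Moreover $\pi_\sharp T=Q\cur{B_r}$, and $\|T\|(\bB_\rho(q))\leq\Lambda\rho^m$ for all balls.
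\item[(c)] $u:B_r\to\R^n$ is \emph{minimal}, meaning that $M:=\{(x,u(x),\Psi(x,u(x)))\}$ is a minimal submanifold of $\Sigma$. Moreover $\|u\|_{C^3}\leq\kappa$, and $|y-u(x)|\leq h$ on $\spt(T)$.
\end{itemize}
\end{assumption}

In particular $\|T\|(\bC_\rho(x))\leq C\rho^m$ for $\rho\geq h$. By monotonicity, $\|T\|(\bB_\rho(q))\geq c\rho^m$ if $q\in\spt(T)$ and $\bB_\rho(q)\subset\bC_r$.

Our estimates hold up to a margin $\sigma\in]0,r/20]$ from the boundary, and negative powers of $\sigma$ will be harmless. We write
\[
a\lesssim b\quad\text{for}\quad a\leq\sigma^{-C}b,
\]
and we call $h$ \emph{small} if $h\leq\sigma^{C}$ for a sufficiently large $C$. Neither notion changes if $\sigma$ is divided by $10$. It is thus enough to prove on $\bC_{r-10\sigma}$ what is claimed on $\bC_{r-\sigma}$.

Let $h$ be small. The nearest point projection $\p$ onto $M$ is of class $C^2$ near the set $\mathbf U:=\{q\in\Sigma:|x|<r-3h,\ |y-u(x)|\leq h\}$. We define
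\[
z:=q-\p(q),\qquad d:=|z|,\qquad\theta:=|\vec T(q)-\vec M(\p(q))|.
\]
On $\mathbf U$ the distance $d$ is comparable to $|y-u(x)|$.

\begin{proposition}\label{p:est}
Under Assumption \ref{a:flat}, if $h$ is small, then
\begin{gather}
\sup_{\spt(T)\cap\bC_{t-\tau}}d^2\leq C\tau^{-m}\int_{\bC_t}d^2\,d\|T\|\qquad\text{for }0<\tau<t\leq r-\sigma,\label{e:sup}\\
\int_{\bC_{r-\sigma}}\theta^2\,d\|T\|\lesssim h^2,\label{e:cacc}\\
\int_{\bC_{r-\sigma}}\theta^3\,d\|T\|\lesssim h^{2+\gamma}.\label{e:cubic}
\end{gather}
\end{proposition}

The first two estimates are proved in this section and the third in the next.

\subsection{First variation: proof of \eqref{e:sup}}
Let $S$ and $P$ be the orthogonal projections onto the tangent planes of $T$ at $q$ and of $M$ at $\p(q)$. Let $A$ be the second fundamental form of $M$ in $\R^N$ at $\p(q)$, let $H_M:=\tr A$, and define $A_z$ by $A_ze\cdot e'=A(e,e')\cdot z$. Then
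\[
D\p=(\Id-A_z)^{-1}P .
\]
Let $H_T$ be the trace over $S$ of the second fundamental form $A_\Sigma$ of $\Sigma$. For $C^1$ fields $X$ which vanish near $\partial\bC_r$,
\begin{equation}\label{e:fv}
\int\big(\tr(S\,DX)+X\cdot H_T\big)\,d\|T\|=0 .
\end{equation}
The vectors $H_T$ and $H_M$ are normal to $\Sigma$ at $q$ and $\p(q)$ respectively, and $z$ is the chord joining these points. Hence
\begin{equation}\label{e:chord}
|z\cdot H_T|+|z\cdot H_M|\leq C\kappa d^2,\qquad|H_T-H_M|\leq C(d+\theta).
\end{equation}
Set $L:=P^\perp SP$, which is the slope of $T$ over $M$ to first order, and $\Gamma:=P-PSP\geq0$. We have $\tr\Gamma=\tr(SP^\perp)=\frac12|S-P|^2$ and $\Gamma-\Gamma^2=L^TL$. Consequently
\begin{equation}\label{e:slope}
\Gamma=L^TL+O(\theta^3),\qquad\theta^2=|L|^2+O(\theta^3).
\end{equation}
Since $Dz=P^\perp-A_zP+O(d^2)$, \eqref{e:chord} gives
\begin{equation}\label{e:divz}
\tr(S\,Dz)+z\cdot H_T=\tr\Gamma+\tr(\Gamma A_z)+O(d^2)\geq-Cd^2 .
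\end{equation}

Fix $q_0\in\spt(T)\cap\bC_{t-\tau}$. For $\rho\leq\tau$ let $a:=(\rho^2-|q-q_0|^2)_+$ and $\phi(\rho):=\int a^2d^2\,d\|T\|$. By \eqref{e:divz}, the choice $X=a^3z$ in \eqref{e:fv} yields $\int a^2z\cdot S(q-q_0)\,d\|T\|\geq-C\rho^2\phi$. The choice $X=a^2d^2(q-q_0)$ then yields $4\int ad^2|S(q-q_0)|^2\,d\|T\|\geq(m-C\rho)\phi$. Therefore
\[
\rho\phi'=4\phi+4\int ad^2|q-q_0|^2\,d\|T\|\geq(m+4-C\rho)\phi .
\]
So $e^{C\rho}\rho^{-m-4}\phi$ is nondecreasing. Its limit at $0$ is at least $c\,d(q_0)^2$, and \eqref{e:sup} follows.

\subsection{The flattened current}
The map $\Xi(x,y,y'):=(x,y-u(x),y'-\Psi(x,y))$ satisfies $|D\Xi-\Id|+|D^2\Xi|\leq C\kappa$. It sends $\Sigma$ into $\R^m\times\R^n$, where we use the coordinates $(x,w)$, and it sends $M$ into $\R^m$. The current $R:=\Xi_\sharp T$ is supported in the slab $\{|w|\leq h\}$.

Let $\vec e$ orient $\R^m$ and let $dx$ be its volume form. For an integer rectifiable $Z$ and a Borel set $U$ we define the excess
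\[
\be(Z,U):=\frac12\int_U|\vec Z-\vec e\,|^2\,d\|Z\|=\|Z\|(U)-(Z\res U)(dx),
\]
omitting $U$ when it is the whole space. We set $\vartheta:=|\vec R-\vec e\,|$. At corresponding points,
\begin{equation}\label{e:tilts}
|\vartheta-\theta|\leq C\kappa(\theta+d).
\end{equation}

\begin{lemma}\label{l:quasi}
Let $t<r-3h$ and let $U\subset\bC_t$ be Borel. If $Z$ is integer rectifiable, supported in $\bar\bC_t\cap\{|w|\leq h\}$, and $\partial Z=\partial(R\res U)$, then
\begin{equation}\label{e:quasi}
\be(R,U)\leq(1+C\kappa)\,\be(Z)+C\kappa h^2\|R\|(U).
\end{equation}
\end{lemma}

\begin{proof}
The form $\omega:=\p^*\mathrm{vol}_M$ is exact. By \eqref{e:chord}, $\det(\Id-A_z)=1+O(\kappa d^2)$ on $\mathbf U$. Hence, for every unit $m$-vector $\xi$ at a point of $\mathbf U$,
\begin{equation}\label{e:calib}
1-\omega(\xi)=\tfrac12|\xi-\vec M\circ\p|^2+O(\kappa d^2).
\end{equation}
The currents $\Xi^{-1}_\sharp(R\res U)$ and $\Xi^{-1}_\sharp Z$ take the same value on $\omega$, and the first is minimizing. We subtract this value from both masses and apply \eqref{e:calib}, and then \eqref{e:tilts}, which holds for both currents. This gives \eqref{e:quasi} with the additional term $C\kappa h^2\mass(Z)$. That term is absorbed because $\mass(Z)\leq\be(Z)+\|R\|(U)$.
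\end{proof}

Let $\nu_0:=dx(\vec R)$. Let $\nu^a_i$ be the value on $\vec R$ of the form obtained from $dx$ by replacing $dx^i$ with $dw^a$, so that $|\nu_i^a|\leq\vartheta$. For a function $\psi$ of $w$, let $\Phi_\psi(x):=\langle R,\pi,x\rangle(\psi)$ be its integral on the slice over $x$. Testing $\partial R=0$ with $\psi(w)$ times an $(m-1)$-form in $x$, we find for $\psi\in C^1$
\begin{equation}\label{e:slices}
\Phi_\psi\,dx=\pi_\sharp(\psi\nu_0\|R\|),\qquad\partial_i\Phi_\psi=\pi_\sharp\Big(\sum_a\partial_a\psi\,\nu_i^a\|R\|\Big).
\end{equation}
By approximation, every Lipschitz $\psi$ satisfies
\begin{equation}\label{e:bv}
|D\Phi_\psi|\leq C\Lip(\psi)\,\pi_\sharp(\vartheta\|R\|).
\end{equation}

\subsection{Hole filling: proof of \eqref{e:cacc}}
Let $r-2\sigma\leq t'<t\leq r-\sigma$. Take a cutoff $\chi(x)$ with values in $[0,1]$, equal to $0$ on $B_{t'}$ and to $1$ near $\partial B_t$, with $|D\chi|\leq2/(t-t')$. Let $Z$ be the image of $R\res\bC_t$ under $(x,w)\mapsto(x,\chi(x)w)$. Over $B_{t'}$ it equals $Q\cur{B_{t'}}$.

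Elsewhere the image $\xi$ of $\vec R$ has horizontal component $\nu_0$, and its other components are bounded by $C(\vartheta+h|D\chi|)$. Thus $|\xi|-\nu_0\leq C(\vartheta+h|D\chi|)^2$: this is clear if $\nu_0\geq\frac12$, and otherwise $\vartheta\geq1$. With $\phi(t):=\be(R,\bC_t)$, Lemma \ref{l:quasi} gives
\[
\phi(t')\leq C\big(\phi(t)-\phi(t')\big)+\frac{Ch^2}{(t-t')^2},\qquad\text{so}\qquad\phi(t')\leq\frac C{C+1}\phi(t)+\frac{h^2}{(t-t')^2}.
\]
The usual iteration \cite[Lemma 6.1]{Giu} yields $\phi(r-2\sigma)\leq C\sigma^{-2}h^2$. We conclude by \eqref{e:tilts}.

\section{Higher integrability of the tilt}\label{s:gehring}

\subsection{Approximation and competitors}
Set $\beta:=\frac1{4m}$. In the next two lemmas $\mathbb D\subset\R^n$ is a closed ball, and $R$ is any integer rectifiable current in $B_4\times\R^n$, with no boundary there, such that
\[
\spt(R)\subset B_4\times\mathbb D,\qquad\pi_\sharp R=Q'\cur{B_4},\quad1\leq Q'\leq C,\qquad\be(R,\bC_4)\leq E .
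\]
The number $E>0$ is assumed to be sufficiently small. The first lemma does not involve minimality and is proved in the appendix.

\begin{lemma}\label{l:lip}
There are a Borel set $K\subset B_3$ and a map $f:B_3\to\cA_{Q'}(\mathbb D)$ such that $\bG_f$ coincides with $R\res\{\nu_0\neq0\}$ over $K$, and
\[
\Lip(f)\leq CE^\beta,\qquad|B_3\setminus K|+\mass\big((R-\bG_f)\res\bC_3\big)\leq CE^{1-2\beta},\qquad\Dir(f,B_3)\leq CE.
\]
\end{lemma}

\begin{lemma}\label{l:comp}
Let $\kappa'\in[0,1]$ and $a\geq0$. Assume that $\be(R,\bC_t)\leq(1+\kappa')\be(Z)+a$ whenever $t<3$ and $Z$ is an integer rectifiable current in $\bar B_3\times\mathbb D$ with $\partial Z=\partial(R\res\bC_t)$. Let $J\geq1$ be an integer and let $g:B_3\to\cA_{Q'}(\mathbb D)$ satisfy $\Lip(g)+J\sup\cG(f,g)\leq E^{\beta/2}$. Then, for some $t\in\{2,2+\frac1J,\dots,3-\frac1J\}$,
\begin{align*}
\be(R,\bC_t)\leq{}&\big(\tfrac12+\kappa'+CE^\beta\big)\Dir(g,B_t)+\frac CJ\big(E+\Dir(g,B_3)\big)\\
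&+CJ^2\int_{B_3\setminus B_2}\cG(f,g)^2+CJ^2E^{1+\beta}+a .
\end{align*}
\end{lemma}

\begin{proof}
Choose $t$ so that $B_{t+1/J}\setminus B_t$ carries at most a fraction $1/J$ of $\int_{B_3}(|Df|^2+|Dg|^2)$. Let $\chi$ be a cutoff equal to $0$ on $B_t$ and to $1$ outside $B_{t+1/(2J)}$. Define $g'$ by projecting onto $\mathbb D$ the values of
\[
\bm\xi^{-1}\circ\bm\rho\big((1-\chi)\,\bm\xi\circ g+\chi\,\bm\xi\circ f\big).
\]
Then $|Dg'|\leq C(|Df|+|Dg|+J\cG(f,g))\leq CE^{\beta/2}$.

By slicing, there is $t'\in]t+\frac1{2J},t+\frac1J[$ such that the cycle $\partial((R-\bG_f)\res\bC_{t'})$ has mass at most $CJE^{1-2\beta}$. By the isoperimetric inequality it bounds a current $Z'$ in the convex set $\bar B_3\times\mathbb D$, with
\[
\mass(Z')\leq C(JE^{1-2\beta})^{\frac m{m-1}}\leq CJ^2E^{1+\beta}.
\]
The current $Z:=\bG_{g'}\res\bC_{t'}+Z'$ has the same boundary as $R\res\bC_{t'}$. The area formula gives $\be(Z)\leq(\frac12+CE^\beta)\Dir(g',B_{t'})+2\mass(Z')$, and the claim follows.
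\end{proof}

\begin{remark}\label{r:planes}
Suppose that the integer rectifiable currents $R_k$ have no boundary in a ball, bounded mass, and excess tending to $0$. Then $R_k-\vec e\,\|R_k\|\to0$ in mass. A subsequence therefore converges to an integer rectifiable cycle $R_\infty=\vec e\,\|R_\infty\|$, and $\|R_k\|\rightharpoonup\|R_\infty\|$. The condition $\partial R_\infty=0$ says that $\|R_\infty\|$ is invariant under horizontal translations. Thus $R_\infty$ is a locally finite sum of horizontal planes with positive integer multiplicities.
\end{remark}

\subsection{Reverse H\"older inequality}
We return to $R=\Xi_\sharp T$ and set $p:=\frac{2m}{m+2}\in[1,2[$. In the rest of this section, integrals in the ambient space are taken with respect to $\|R\|$.

\begin{lemma}\label{l:rh}
For each $\eta>0$ there is $C_\eta$ such that, if $q\in\spt(R)$ and $\bB_{12\rho}(q)\subset\bC_{r-\sigma}$, then
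\[
\fint_{\bB_\rho(q)}\vartheta^2\leq\eta\fint_{\bB_{12\rho}(q)}\vartheta^2+C_\eta\Big(\fint_{\bB_{12\rho}(q)}\vartheta^p\Big)^{2/p}+Ch^2 .
\]
\end{lemma}

\begin{proof}
Translate and dilate so that $q=0$ and $\rho=1$, and set $E:=\be(R,\bB_{12})$. As $\vartheta\leq2$, the inequality is trivial if $E$ is larger than a constant depending on $\eta$. We may thus take $E$ positive and as small as we like.

There is then $b\in[3,4]$ such that $\spt(R)$ misses $\{|x|\leq4,\ |w|=b\}$. Indeed, along any sequence with $E\to0$, Remark \ref{r:planes} and the lower mass bound show that the supports subconverge in $\bar\bB_6$ to finitely many horizontal planes. The restriction of $R$ to $\{|x|<4,\ |w|<b\}$ has no boundary in $\bC_4$. By the constancy theorem it projects onto some $Q'\cur{B_4}$, and the mass bounds give $1\leq Q'\leq C$.

Apply Lemma \ref{l:lip} to this restriction. By the Sobolev--Poincar\'e inequality for $\bm\xi\circ f$, some value $g:=f(x_0)$ satisfies
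\[
\int_{B_3}\cG(f,g)^2\leq C\Big(\int_{B_3}|Df|^p\Big)^{2/p}\leq C\Big(\int_{\bB_{12}}\vartheta^p\Big)^{2/p}+CE^{(1-2\beta)(1+2/m)}.
\]
The last exponent is larger than $1$. By Lemma \ref{l:quasi}, we can apply Lemma \ref{l:comp} to the constant map $g$, with $a=Ch^2$. We get
\[
\be(R,\bB_1)\leq\frac CJE+CJ^2\Big(\int_{\bB_{12}}\vartheta^p\Big)^{2/p}+J^2o(E)+Ch^2 .
\]
It remains to choose first $J$ large and then $E$ small.
\end{proof}

\subsection{Proof of \eqref{e:cubic}}
We follow Gehring \cite{Geh} and Giaquinta--Modica \cite{GM}. Let $\varphi(q):=(r-\sigma-|x|)_+$ and consider the bounded function $W:=\varphi^{m/2}(\vartheta+h)$. Set
\[
\lambda_0^2:=C\int_{\bC_{r-\sigma}}(\vartheta+h)^2\lesssim h^2 .
\]
Here $C$ is so large that $\fint_{\bB_\rho(q)}W^2\leq\lambda_0^2$ whenever $q\in\spt(R)$ and $0<\frac{\varphi(q)}{240}\leq\rho\leq\frac{\varphi(q)}2$.

Let $\lambda>\lambda_0$ and let $q$ be a Lebesgue point with $W(q)>\lambda$. Among the radii $\rho\leq\varphi(q)/2$ with $\fint_{\bB_\rho(q)}W^2>\lambda^2$, choose one larger than half of their supremum. The averages of $W^2$ on $\bB_{12\rho}(q)$ and $\bB_{60\rho}(q)$ are then at most $\lambda^2$, and $\varphi$ is comparable to $\varphi(q)$ on these balls. Lemma \ref{l:rh}, with a fixed small $\eta$, gives $\lambda^p\leq C\fint_{\bB_{12\rho}(q)}W^p$. Hence
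\[
\int_{\bB_{60\rho}(q)}W^2\leq C\lambda^2\rho^m\leq C\lambda^{2-p}\int_{\bB_{12\rho}(q)\cap\{W>c\lambda\}}W^p .
\]
By Vitali's covering lemma, $\int_{\{W>\lambda\}}W^2\leq C\lambda^{2-p}\int_{\{W>c\lambda\}}W^p$. We multiply by $\gamma\lambda^{\gamma-1}$ and integrate over $\lambda>\lambda_0$ to obtain
\[
\int W^{2+\gamma}\leq\lambda_0^\gamma\int W^2+C\gamma\int W^{2+\gamma},
\]
with $C$ independent of $\gamma\leq1$. For small $\gamma$ we conclude that $\int W^{2+\gamma}\lesssim h^{2+\gamma}$. Since $\theta\leq2$, this and \eqref{e:tilts} prove \eqref{e:cubic}.\qed

\section{Centering}\label{s:center}

The average of the sheets of $T$ is the function $b(x):=Q^{-1}\langle T,\pi,x\rangle(y)$.

\begin{proposition}[Centered graph]\label{p:center}
Under Assumption \ref{a:flat}, if $h$ is small, there is a minimal $u':B_{r-\sigma}\to\R^n$ such that, on $B_{r-\sigma}$,
\begin{equation}\label{e:center}
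\|u'-u\|_{C^0}\lesssim h,\qquad\|u'-u\|_{C^3}\lesssim h^\gamma,\qquad\|b-u'\|_{L^1}\lesssim h^{1+\gamma}.
\end{equation}
\end{proposition}

\subsection{The minimal surface system}\label{ss:system}
Write $\bJ u:=(u,Du)$. The area of $M$ is $\int F(x,\bJ u)\,dx$, where $F$ is a smooth function of $Du$ and $D\Psi(x,u)$. Primes on $F$ denote derivatives in the variable $\bJ u$. The second variation
\[
\cB(v,\zeta):=\int\mathbf a(x)(\bJ v,\bJ\zeta),\qquad\mathbf a(x):=F''(x,\bJ u(x)),
\]
has $C^{0,\eps}$ coefficients which differ by $O(\kappa)$ from those of $\int Dv:D\zeta$. It is therefore coercive on $W^{1,2}_0$.

The Euler--Lagrange system can be written as $\Delta u=\cN(u)$, where
\[
\cN(u)=\mathbf a_1(x,\bJ u):D^2u+\mathbf a_2(x,\bJ u).
\]
The coefficients $\mathbf a_1,\mathbf a_2$ have $C^{1,\eps}$ norm $O(\kappa_0)$ on $\{|\bJ u|\leq C\kappa_0\}$. Hence $\cN:C^{2,\eps}\to C^{0,\eps}$ has Lipschitz constant $O(\kappa_0)$ on functions of norm $O(\kappa_0)$. The Schauder estimate for the Dirichlet problem for $\Delta$ is uniform on balls of radius at most $9$. The contraction principle thus gives two facts.
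\begin{itemize}
\item[(S1)] If $t<r$ and $\|v_0\|_{C^3(\bar B_t)}\leq c$, there is $v$ such that $u+v$ is minimal in $B_t$, $v=v_0$ on $\partial B_t$, and $\|v\|_{C^{2,\eps}}\leq C\|v_0\|_{C^3}$.
\item[(S2)] Under Assumption \ref{a:flat}(a) alone, there is a minimal function on $B_9$ with $C^{2,\eps}$ norm at most $C\kappa$.
\end{itemize}
Differentiating the system, we also have interior $C^{3,\eps}$ estimates for these solutions.

\subsection{Proof of Proposition \ref{p:center}}
\emph{Step 1.} We show that the $BV$ function $\bar v:=b-u$ almost solves the linearized system. The mass of $T$ is stationary under the deformations $(x,y)\mapsto(x,y+t\zeta(x))$ of $\Sigma$, for $\zeta\in C_c^1(B_{r-\sigma})$. Where $\nu_0\geq\frac12$, the tangent plane of $R$ is the graph of the matrix $\nu/\nu_0$, with $\nu=(\nu^a_i)$. There the density of the first variation with respect to $\|R\|$ is $\nu_0F'(x,\bJ u+(w,\nu/\nu_0))\cdot\bJ\zeta$. By Taylor's formula it equals
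\[
\nu_0F'(x,\bJ u)\cdot\bJ\zeta+\mathbf a(x)\big((\nu_0w,\nu),\bJ\zeta\big)+O\big((h+\vartheta)^{1+\eps}|\bJ\zeta|\big).
\]
This expression is also valid where $\nu_0<\frac12$, because there $\vartheta\geq1$ and all terms are $O(|\bJ\zeta|)$. The first term has integral $Q\int F'(x,\bJ u)\cdot\bJ\zeta\,dx=0$. By \eqref{e:slices} the second has integral $Q\cB(\bar v,\zeta)$. Hence \eqref{e:cacc} gives
\begin{equation}\label{e:weak}
|\cB(\bar v,\zeta)|\lesssim h^{1+\eps}\|\zeta\|_{C^1}.
\end{equation}

\emph{Step 2.} Let $\lambda:=h^{\eps/(4m+12)}$, so that $h\leq\lambda\leq\sigma$. Let $\varrho_\lambda$ be a standard mollifier, and set $v_0:=\bar v*\varrho_\lambda$ on $B:=B_{r-2\sigma}$. We have $|\bJ\bar v|\leq C\pi_\sharp((h+\vartheta)\|R\|)$ as measures, and $(\pi_\sharp\|R\|)*\varrho_\lambda\leq C$. By Cauchy--Schwarz and \eqref{e:cacc},
\begin{equation}\label{e:moll}
\big\||\bJ\bar v|*\varrho_\lambda\big\|_{L^2(B)}\lesssim h,\qquad\|v_0-\bar v\|_{L^1(B)}\lesssim\lambda h,\qquad\|v_0\|_{C^3(B)}\lesssim\lambda^{-m-3}h .
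\end{equation}
For $\zeta\in C^1_c(B)$, the H\"older continuity of $\mathbf a$ gives
\[
|\cB(v_0,\zeta)-\cB(\bar v,\zeta*\varrho_\lambda)|\leq C\lambda^\eps\int(|\bJ\bar v|*\varrho_\lambda)\,|\bJ\zeta| .
\]
Since $\|\zeta*\varrho_\lambda\|_{C^1}\leq C\lambda^{-m/2}\|\zeta\|_{W^{1,2}}$, we infer from \eqref{e:weak} that
\[
|\cB(v_0,\zeta)|\lesssim(\lambda^\eps h+\lambda^{-m/2}h^{1+\eps})\|\zeta\|_{W^{1,2}}\lesssim h^{1+\gamma}\|\zeta\|_{W^{1,2}} .
\]

\emph{Step 3.} Let $v$ be given by (S1) on $B$, and set $u':=u+v$. Both $u$ and $u'$ are minimal, so Taylor's formula yields
\[
|\cB(v,\zeta)|\leq C\|v\|_{C^1}^{1+\eps}\|\zeta\|_{W^{1,2}}\lesssim h^{1+\eps/2}\|\zeta\|_{W^{1,2}}.
\]
Taking $\zeta=v-v_0\in W^{1,2}_0(B)$, coercivity gives $\|v-v_0\|_{W^{1,2}}\lesssim h^{1+\gamma}$. With \eqref{e:moll}, this proves the third estimate in \eqref{e:center} and shows that $\|v\|_{L^2}\lesssim h$.

As the difference of two solutions, $v$ solves a homogeneous linear elliptic system in divergence form with $C^{0,\eps}$ coefficients. The interior $L^2$--$L^\infty$ bound gives the first estimate. The second follows by interpolation with the interior bound $\|v\|_{C^{3,\eps}}\lesssim1$.\qed

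\section{Blow-up and capacitary argument}\label{s:blowup}

\begin{theorem}[Decay]\label{t:decay}
Given $s\in]m-2,m-1[$ and $\eta,\alpha>0$, there is $\kappa_1>0$ with the following property. Let Assumption \ref{a:flat} hold with $r=8$ and $\kappa,h\leq\kappa_1$, and suppose that
\begin{equation}\label{e:thick}
\cH^s_\infty\big(\{q\in\bC_1:\Theta(T,q)\geq Q\}\big)\geq\eta .
\end{equation}
Then the function $u'$ of Proposition \ref{p:center}, with $\sigma=\frac14$, satisfies $|y-u'(x)|\leq\alpha h$ on $\spt(T)\cap\bC_1$.
\end{theorem}

\begin{proof}
Consider a sequence of counterexamples with $\kappa_k,h_k\to0$. We replace $u_k$ by $u_k'$, $r$ by $7$, $\kappa_k$ by $\kappa_k+Ch_k^\gamma$ and $h_k$ by $Ch_k$. Then Assumption \ref{a:flat} still holds, and $\|b_k-u_k\|_{L^1}=o(h_k)$. It suffices to show that, along a subsequence, $d=o(h_k)$ uniformly on $\spt(T_k)\cap\bC_1$.

By \eqref{e:cacc}, Lemma \ref{l:lip} applies to the flattened currents $R_k$ with $E_k=Ch_k^2$ and $\mathbb D=\{|w|\leq h_k\}$. It gives sets $K_k$ and maps $f_k$. A subsequence of $f_k/h_k$ converges in $L^2$ to a map $f\in W^{1,2}(B_3,\cA_Q)$ with values in the closed unit ball. Since $\bm\eta\circ f_k=b_k-u_k$ on $K_k$, we have $\bm\eta\circ f=0$.

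\medskip
\emph{Step 1: $f$ is Dir-minimizing in $B_2$.} For $t\leq3$,
\begin{equation}\label{e:lsc}
\Dir(f,B_t)\leq\liminf_kh_k^{-2}\int_{B_t\cap K_k}|Df_k|^2\leq\liminf_k2h_k^{-2}\,\be(R_k,\bC_t).
\end{equation}
The second inequality is the area formula. For the first, recall from \cite{DS1} that $|Df|^2=\sum_j|\partial_jf|^2$, where $|\partial_jf|=\sup_i|\partial_j\cG(f,P_i)|$ for a dense sequence $P_i\in\cA_Q$. So $|\partial_jf|$ is dominated by every weak $L^2$ limit of $h_k^{-1}|\partial_jf_k|$. Multiplication by $\mathbf 1_{K_k}$ does not alter these limits, because $|B_3\setminus K_k|\to0$.

Let $g\in W^{1,2}(B_3,\cA_Q)$ agree with $f$ outside $B_2$. After a projection, we may suppose that its values lie in the closed unit ball. Given $J$, Lipschitz truncation provides a Lipschitz map $g_J$, with values in the same ball, such that
\[
\int_{\{g_J\neq g\}}\big(|Dg_J|^2+\cG(g_J,g)^2\big)\leq J^{-3}.
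\]
For large $k$ we apply Lemma \ref{l:comp} to $h_kg_J$, with $\kappa'=C\kappa_k$ and $a=C\kappa_kh_k^2$. Along a subsequence the radius $t$ is constant, and \eqref{e:lsc} gives
\[
\Dir(f,B_t)\leq\Dir(g,B_t)+\frac CJ\big(1+\Dir(g,B_3)\big).
\]
We cancel the energy in $B_t\setminus B_2$ and let $J\to\infty$. This shows that $\Dir(f,B_2)\leq\Dir(g,B_2)$.

\medskip
\emph{Step 2: selection of points.} Let $F_k$ be the set of $q\in\bC_1$ with $\Theta(T_k,q)\geq Q$ and
\begin{equation}\label{e:morrey}
\be\big(R_k,\bC_\rho(\pi(q))\big)\leq C_1h_k^2\rho^s\qquad\text{for all }\rho\in[h_k,1].
\end{equation}
By Vitali's lemma, the points of $\bC_1$ where \eqref{e:morrey} fails are covered by cylinders of radii $5\rho_i$, with $\rho_i\geq h_k$ and $\sum_i\rho_i^s\leq C/C_1$. Each of them meets $\spt(T_k)$ in a set of diameter at most $C\rho_i$. We can therefore fix $C_1=C_1(\eta)$ so that $\cH^s_\infty(F_k)\geq\eta/2$. A subsequence of the closures $\bar F_k$ converges in the Hausdorff distance to a compact set $F_\infty\subset\bar B_1$, and $\cH^s_\infty(F_\infty)\geq\eta/2$. From now on constants may depend on $s$ and $\eta$.

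\medskip
\emph{Step 3: the sheets of $f$ meet on $F_\infty$.} Let $q_k\in F_k$ converge to $x_0\in F_\infty$. Write $\Xi_k(q_k)=(x_k,w_k)$, and assume that $w_k/h_k\to w_0$. Let $\Phi_k$ be the function $\Phi_\psi$ associated with $R_k$ and $\psi(w)=|w-w_k|/h_k$. By Lemma \ref{l:lip}, $\Phi_k\to\sum_i|f_i-w_0|$ in $L^1(B_3)$.

We first look at the scale $h_k$. Translate $(x_k,w_k)$ to the origin and dilate $R_k$ by $1/h_k$. The new currents lie in $\{|w|\leq2\}$. By \eqref{e:morrey}, their excess in each fixed cylinder is $O(h_k^{s-m+2})$, which tends to $0$. By Remark \ref{r:planes} they subconverge to a sum of horizontal planes of total multiplicity $Q$. The monotonicity formula for $T_k$ at $q_k$ shows that the limit has mass at least $Q|B_t|$ in every ball $\bB_t$. Hence all the planes pass through the origin, which implies
\[
\fint_{B_{h_k}(x_k)}\Phi_k\to0 .
\]

For $\rho\in[h_k,1]$, \eqref{e:bv}, \eqref{e:morrey} and Cauchy--Schwarz give $\rho^{1-m}|D\Phi_k|(B_\rho(x_k))\leq C\rho^{(s-m+2)/2}$. We sum the Poincar\'e inequality over the dyadic radii between $h_k$ and $\rho$, and let $k\to\infty$. The result is
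\[
\fint_{B_\rho(x_0)}\sum_i|f_i-w_0|\leq C\rho^{(s-m+2)/2}\qquad\text{for all }\rho\in]0,1].
\]
As $f$ is continuous, $f(x_0)=Q\cur{w_0}$.

\medskip
\emph{Step 4: conclusion.} Since $\dim_HF_\infty>m-2$, (F3) forces $f=Q\cur{\bm\eta\circ f}=Q\cur0$ in $B_2$. By Lemma \ref{l:lip}, $\int_{\bC_2}d^2\,d\|T_k\|=o(h_k^2)$, and \eqref{e:sup} finishes the proof.
\end{proof}

\section{Frequency function and unique continuation}\label{s:freq}

In this section $\Sigma$ and $T$ satisfy Assumption \ref{a:flat}(a),(b) in $\bC_8$ with $\kappa\leq\kappa_0$, and
\begin{equation}\label{e:tangent}
\Psi(0)=0,\qquad D\Psi(0)=0,\qquad|y|\leq|x|^2\quad\text{on }\spt(T).
\end{equation}
For $0<r<\kappa_0/2$ we consider the nondecreasing function
\[
\bh(r):=\inf\Big\{\sup_{\spt(T)\cap\bC_r}|y-u(x)|\ :\ u\text{ is minimal on }B_r,\ \|u\|_{C^3}\leq\kappa_0-r\Big\}.
\]
The bound on $u$ relaxes as $r$ decreases, which leaves room for centering.

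\begin{theorem}[Unique continuation]\label{t:uc}
If $\bh(r)=O(r^k)$ as $r\downarrow0$ for every $k$, then $0\in\reg(T)$.
\end{theorem}

\begin{definition}[Frequency function]
Let $\Omega$ be the set of $x\neq0$ for which the slice $\langle T,\pi,x\rangle$ is a sum of $Q$ positive unit Dirac masses in $\spt(T)$. Let $\bar q(x)\in\R^N$ be their mean. The \emph{spread} of $T$ at $q$ is
\[
\bs(q):=|S^\perp(q-\bar q(x))|\quad\text{if }x=\pi(q)\in\Omega,\qquad\bs(q):=0\quad\text{otherwise}.
\]
For $k=1,2,3$ we set
\[
\bH_k(t):=\int(t^2-|x|^2)_+^k\,\frac{|Sx|^2}{|x|^2}\,\bs^2\,d\|T\|,\qquad\bH:=\bH_3 .
\]
Where $\bH>0$, the \emph{frequency} is $\bI(t):=t\bH'(t)/\bH(t)=6t^2\bH_2(t)/\bH_3(t)\geq6$.
\end{definition}

The function $\bH$ is of class $C^2$. Since $\bs\leq C\bh(t)$ in $\bC_t$,
\begin{equation}\label{e:upper}
\bH(t)+t\bH'(t)\leq C\bh(t)^2 .
\end{equation}

\begin{proposition}[Frequency estimates]\label{p:freq}
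In the situation of Theorem \ref{t:uc}, assume $\bh>0$, and set $\gamma_1:=\gamma/2$ and $k_0:=m+7$. Fix a sufficiently small $\delta>0$. If $r$ is sufficiently small, $\sigma:=\bh(r)^\delta$ and $t\in[r/2,r-\sigma]$, then
\begin{gather}
\bh(t-\tau)^2\leq\tau^{-k_0}\big(\bH(t)+\bh(r)^{2+\gamma_1}\big)\qquad\text{for }\sigma\leq\tau\leq r/4,\label{e:lower}\\
\bI'(t)\geq-C\,\bI(t)-\frac{\bh(r)^{4+\gamma_1}}{\bH(t)^2}\qquad\text{if }\bH(t)>0 .\label{e:mono}
\end{gather}
\end{proposition}

We first deduce the theorem from the proposition. The point is to find one radius where the last term of \eqref{e:mono} is under control, and to show that it stays so.

\begin{proof}[Proof of Theorem \ref{t:uc}]
Suppose that $\bh(r)=0$ for some $r$. By Arzel\`a--Ascoli and Schauder theory, $\spt(T)\cap\bC_r$ is contained in a $C^{3,\eps}$ minimal graph. It projects onto $B_r$, so it is the whole graph and $0$ is regular.

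We now assume $\bh>0$ and derive a contradiction. Fix $\delta\leq\gamma_1/(8k_0)$ as in Proposition \ref{p:freq}, and set $\sigma(r):=\bh(r)^\delta$ and $\tau(r):=\sigma(r)^{1/(8k_0)}$. For small $r$ we have $\sigma(r)\leq\tau(r)\leq r^2$. Given a radius $r_j$, we write $h_j:=\bh(r_j)$, $\sigma_j:=\sigma(r_j)$ and $t_j:=r_j-\sigma_j$. We call $r_j$ \emph{good} if
\[
\bH(t_j)\geq h_j^{2+\gamma_1/4}.
\]

\emph{Step 1: the starting radius.} There are arbitrarily small $r_0$ with $\bh(r_0-2\tau(r_0))\geq\bh(r_0)/2$. This is Borel's growth argument \cite{Bor}. If it were false, iterating $r\mapsto r-2\tau(r)$ from a small $r$ would at least halve $\bh$ at each step. The steps would add up to at most $C(\delta)\tau(r)<r/2$, and so $\bh(r/2)$ would vanish.

For such an $r_0$, \eqref{e:lower} with $t=t_0$ and $\tau=\tau(r_0)$ gives $\bH(t_0)\geq\frac18\sigma_0^{1/8}h_0^2$. Hence $r_0$ is good and, by \eqref{e:upper}, $\bI(t_0)\leq C\sigma_0^{-1/8}$.

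\medskip
\emph{Step 2: propagation.} Set $r_{j+1}:=r_j-2\sigma_j$. Since $\bh$ is positive and monotone, $r_j\downarrow0$. Note that $t_j-2\sigma_j\leq t_{j+1}<t_j$. We prove by induction that $r_j$ is good and that
\begin{equation}\label{e:ind}
\bH>0\quad\text{and}\quad\bI'\geq-(C+1)\bI\qquad\text{on }[t_j,t_0],
\end{equation}
with $C$ as in \eqref{e:mono}. For $j=0$ this follows from Step 1 and \eqref{e:mono}.

Assume the claim for $j$. Let $t\in[t_{j+1},t_j]$ be the smallest radius with $\bH(t)\geq\bH(t_j)/2$. On $[t,t_j]$ the last term of \eqref{e:mono}, with $r=r_j$, is at most $4h_j^{\gamma_1/2}\leq\bI$. So \eqref{e:ind} holds on $[t,t_0]$. If $r_0$ is small, it follows that $\bI\leq2\bI(t_0)\leq\sigma_0^{-1/4}$ there. Consequently
\[
\log\frac{\bH(t_j)}{\bH(t)}\leq\sigma_0^{-1/4}\,\frac{4\sigma_j}{r_j}\leq4\sigma_0^{-1/4}\sigma_j^{1/2}<\log2 ,
\]
which forces $t=t_{j+1}$. Next, \eqref{e:lower} with $t=t_j$ and $\tau=\sigma_j$ gives $h_{j+1}^2\leq2\sigma_j^{-k_0}\bH(t_j)$. Thus
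\[
h_{j+1}^{2+\gamma_1/4}\leq2h_j^{\gamma_1/4-k_0\delta}\,\bH(t_j)\leq\tfrac12\bH(t_j)\leq\bH(t_{j+1}),
\]
and $r_{j+1}$ is good.

We conclude that $\bI$ is bounded on $]0,t_0]$. Therefore $\bH(t)$ is bounded below by a multiple of a power of $t$. This contradicts \eqref{e:upper} and the decay of $\bh$.
\end{proof}

It remains to prove Proposition \ref{p:freq}. In the rest of the section, integrals in the ambient space are taken with respect to $\|T\|$, and objects defined on $M$ are evaluated at $\p(q)$.

\subsection{Inner variations}
We denote by $\nabla$ and $\dv$ the covariant derivative and the divergence on $M$.

\begin{lemma}\label{l:inner}
Let Assumption \ref{a:flat} hold with $h$ small, and let $Y$ be a $C^1$ tangent field on $M$ supported in $\bar\bC_{r-\sigma}$. Then
\[
\Big|\int\tfrac12|L|^2\dv Y-\tr(L^TL\,\nabla Y)\Big|\leq C\int(|Y|+|\nabla Y|)\,(d^2+d\theta+\theta^3).
\]
\end{lemma}

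\begin{proof}
We use $X:=Y-A_zY$ in \eqref{e:fv}. Write $\simeq$ for equality up to $O((|Y|+|\nabla Y|)(d^2+d\theta))$.

At the point $\p=\p(q)$, the map $DX$ sends a tangent vector $e$ to $\nabla_eY+A(e,Y)$ and a normal vector $e'$ to $-A_{e'}Y$. The off-diagonal part is antisymmetric, so
\[
\tr(S\,DX(\p))=\dv Y-\tr(\Gamma\nabla Y).
\]
Now move $\p$ with velocity $e$, keeping $z$ parallel in the normal bundle. Then $q$ has velocity $(\Id-A_z)e$, and
\[
P\,DX(q)(\Id-A_z)e=(\Id-A_z)\nabla_eY-(\nabla_eA)_zY .
\]
By the Codazzi equations in $\R^N$, it follows that $\tr(P\,DX(q))\simeq\dv Y-z\cdot D_YH_M$. Since $\tr\big((S-P)(DX(q)-DX(\p))\big)\simeq0$, we obtain
\[
\tr(S\,DX(q))\simeq\dv Y-\tr(\Gamma\nabla Y)-z\cdot D_YH_M .
\]

The last term cancels with $X\cdot H_T$. To see this, let $z_0=z+O(d^2)$ be the projection of $z$ onto $T_\p\Sigma$. As $H_M$ is normal to $\Sigma$, we have $z_0\cdot D_YH_M=-H_M\cdot A_\Sigma(z_0,Y)$. As $X\in T_\p\Sigma$, its component normal to $T_q\Sigma$ is $-A_\Sigma(z_0,Y)+O(|Y|d^2)$. By \eqref{e:chord}, $X\cdot H_T\simeq z\cdot D_YH_M$.

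Thus $\int\dv Y=\int\tr(\Gamma\nabla Y)$ up to an admissible error. On the other hand, $(\dv Y)\,\omega$ is the differential of $\p^*(\iota_Y\mathrm{vol}_M)$, so $\int\dv Y=\int(1-\omega(\vec T))\dv Y$. The lemma follows from \eqref{e:calib} and \eqref{e:slope}.
\end{proof}

\subsection{Comparison with a centered graph: proof of \eqref{e:lower}}
Set $h:=2\bh(r)$ and choose a competitor for $\bh(r)$ with height at most $h$. For $\delta$ and $r$ sufficiently small, $\sigma\leq r^2$ and $h$ is small. Apply Proposition \ref{p:center} with margin $\sigma/4$. From now on $u$ denotes the \emph{centered} function, and $M,\p,d,\theta,L$ refer to it.

We have $\|u\|_{C^3}\leq\kappa_0-r+\sigma$, so $u$ is a competitor for $\bh$ at all radii up to $r-\sigma$. Propositions \ref{p:center} and \ref{p:est} give, over $B_{r-\sigma/2}$,
\begin{equation}\label{e:all}
d\lesssim h,\qquad\int\theta^2\lesssim h^2,\qquad\int(d+\theta)^3\lesssim h^{2+\gamma},\qquad\|b-u\|_{L^1}\lesssim h^{1+\gamma}.
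\end{equation}
We write $\Err$ for any quantity whose absolute value is $\lesssim h^{2+\gamma}$.

Every fiber of $\pi$ over $B_r$ meets $\spt(T)$. Hence \eqref{e:tangent} gives $|u|\leq Cr^2$ and, by interpolation, $|Du|\leq Cr$. It follows that $|P-\pi|\leq Ct$. On $M$ we define
\[
a:=(t^2-|x|^2)_+,\qquad V:=Px=\tfrac12\nabla|x|^2,\qquad\mu:=\frac{|V|^2+h}{|x|^2+h}=1-\frac{|P^\perp x|^2}{|x|^2+h}.
\]
The term $h$ serves only to make $\mu$ differentiable at $x=0$. For $|x|\leq t$ we have $|P^\perp x|\leq Ct|x|$ and $|D(P^\perp x)|\leq Ct$ along $M$. Therefore
\begin{equation}\label{e:radial}
\mu=1+O(t),\quad\nabla V=\Id+O(t),\quad\nabla(V/\mu)=\Id+O(t),\quad|V|^2=\mu\,(t^2-a)+O(h).
\end{equation}

Set $H_k:=\int a^k\mu\,d^2$. We claim that
\begin{equation}\label{e:same}
H_k=\bH_k(t)+\Err\qquad\text{for }k=1,2,3 .
\end{equation}
Let $q\in\spt(T)$ lie over $x\in\Omega$, and let $q_u$ be the point of $M$ over $x$. Then $|q-q_u|\leq Cd$, $P^\perp(q-q_u)=z+O(d^2)$ and $|\bar q(x)-q_u|\lesssim|b-u|+h^2$. Thus, over $\Omega$,
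\[
|\bs-d|\lesssim|b-u|+h\theta+h^2\qquad\text{and}\qquad\bs+|b-u|\lesssim h .
\]
Almost every slice over the complement of $\Omega$ has a negatively oriented point, where $\theta\geq1$. By the area formula, $|B_{r-\sigma/2}\setminus\Omega|\lesssim h^2$. Moreover $1\leq2\,dx(\vec T)+C\theta^2$, so every bounded Borel function $\phi\geq0$ on $B_{r-\sigma/2}$ satisfies
\[
\int\phi(x)\,d\|T\|\lesssim\int\phi\,dx+h^2\sup\phi .
\]
We apply this to $|b-u|\mathbf 1_\Omega$ and to $1-\mathbf 1_\Omega$. By \eqref{e:all} we get $\int_{\bC_{r-\sigma/2}}|\bs^2-d^2|=\Err$.

It remains to compare the weights, one of which is evaluated at $\p(q)$ and the other at $q$. Both are bounded, and their difference is $\lesssim\theta+h^{1/2}$ where $|x|\geq h^{1/4}$. The remaining region has mass at most $Ch^{m/4}\leq Ch^{1/2}$. This proves \eqref{e:same}.

Finally, $a\geq c\tau^2$ on $\spt(T)\cap\bC_{t-\tau/2}$. So \eqref{e:sup} gives $\bh(t-\tau)^2\leq C\tau^{-m-6}H_3$. If $\delta$ and $r$ are small, then $|\Err|\leq\bh(r)^{2+\gamma_1}$, and \eqref{e:lower} follows from \eqref{e:same}.

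\subsection{First variations: proof of \eqref{e:mono}}
Set
\[
D_k:=\int a^k|L|^2,\qquad E_k:=\int a^k\,z\cdot LV,\qquad G:=\int a^3\,\frac{|LV|^2}\mu .
\]
By Cauchy--Schwarz, $E_3^2\leq H_3G$. Note also that $z\cdot SV=z\cdot LV$, and that $\nabla a=-2V$ where $a>0$. We perform three variations. In each of them \eqref{e:all} allows us to put the terms which are cubic in $(d,\theta)$ into $\Err$.

For $k=2,3$, the field $X=a^kd^2V$ in \eqref{e:fv} gives $2E_k+\int d^2\dv(a^kV)=\Err$. By \eqref{e:radial} and \eqref{e:same},
\begin{equation}\label{e:v1}
2E_k=J_k+O(t\bH_k)+\Err,\qquad\text{where }J_k:=2kt^2\bH_{k-1}-(m+2k)\bH_k .
\end{equation}
The field $X=a^{k+1}z$, together with \eqref{e:divz} and \eqref{e:slope}, gives
\begin{equation}\label{e:v2}
D_{k+1}=2(k+1)E_k+O(t\bH_k)+\Err=(k+1)J_k+O(t\bH_k)+\Err .
\end{equation}
Lastly, we apply Lemma \ref{l:inner} to $Y=a^4V/\mu$. By \eqref{e:radial},
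\[
|L|^2\dv Y-2\tr(L^TL\,\nabla Y)=(m+6+O(t))\,a^4|L|^2-8t^2a^3|L|^2+16a^3\frac{|LV|^2}\mu+O(h\theta^2).
\]
We have $|Y|+|\nabla Y|\leq Ct^2a^3$ and $\theta\leq C(|L|+\theta^2)$, while $2t^2a^3d|L|\leq t^3a^2d^2+ta^4|L|^2$. Hence
\begin{equation}\label{e:v3}
8t^2D_3=(m+6)D_4+16G+O(tD_4+t^3\bH_2)+\Err .
\end{equation}

The functions $J_k$ depend only on $T$. Since $\bH_k'=2kt\bH_{k-1}$, they satisfy the exact identities
\[
J_3=t\bH'-(m+6)\bH,\qquad J_3'=6tJ_2,\qquad\bI=m+6+J_3/\bH .
\]
Also $\bH+|J_3|\leq Ct^2\bH_2$. Inserting \eqref{e:v2} in \eqref{e:v3}, we therefore find
\[
tJ_3'=(m+6)J_3+4G+O(t^3\bH_2)+\Err .
\]
Because $\bH_2\lesssim h^2$, this gives
\[
t\,\bH^2\,\bI'=tJ_3'\bH-J_3\big(J_3+(m+6)\bH\big)=4G\bH-J_3^2+O(t^3\bH_2\bH)+h^2\Err .
\]
On the other hand, $G\lesssim h^2$. So $E_3^2\leq H_3G$, \eqref{e:same} and \eqref{e:v1} imply
\[
4G\bH\geq J_3^2-Ct\bH|J_3|-h^2|\Err|\geq J_3^2-Ct^3\bH_2\bH-h^2|\Err| .
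\]
We divide by $t\bH^2$ and recall that $t\geq\sigma$. The outcome is $\bI'\geq-C\bI-\sigma^{-C}h^{4+\gamma}\bH^{-2}$, which is \eqref{e:mono} for small $\delta$ and $r$.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:end}

Under Assumption \ref{a:contra} we construct a singular point to which Theorem \ref{t:uc} applies.

\subsection{Choice of the point and of the first scale}
By (F1), there are an integer $Q$ and $s\in]m-2,m-1[$ such that the set $\cS$ of singular points of density $Q$ has dimension larger than $s$. By Lemma \ref{l:scales}, after a translation we have $0\in\cS$, and there are $\eta,\delta>0$ such that
\[
\cJ:=\big\{j\in\N:\cH^s_\infty\big((8^j\cS)\cap\bB_1\big)\geq\eta\big\}
\]
has lower density larger than $\delta$.

The quantity $\#(\cJ\cap[0,j[)-\delta j$ tends to $+\infty$. Minimizing it over half-lines, we find infinitely many $j$ such that
\begin{equation}\label{e:pliss}
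\#\big(\cJ\cap[j,j+i[\big)\geq\delta i\qquad\text{for all }i\geq1 .
\end{equation}
These $j$ belong to $\cJ$. Let $T^j$ be the dilation of $T$ by $8^j$. Along a subsequence of these indices, $T^j$ converges to a tangent cone. By the upper semicontinuity of the density and of $\cH^s_\infty$, the points of the cone with density at least $Q$ form a set of dimension at least $s$. By (F1) the cone is a plane of multiplicity $Q$. We choose coordinates in which it is $Q\cur{\R^m}$ and $T_0\Sigma=\R^{m+n}\times\{0\}$.

Let $\kappa_*>0$ be a small number, to be fixed below. Take $j$ large in the subsequence, and replace $T$ by $T^j\res(\bC_8\cap\bB_9)$, rescaling $\Sigma$ and shifting $\cJ$ accordingly. Then \eqref{e:pliss} holds with $j=0$. By the convergence of the supports and (S2), Assumption \ref{a:flat} holds with $r=8$, some minimal $u_0$, and $\kappa,h\leq\kappa_*$. By monotonicity, $\Lambda$ does not depend on $\kappa_*$.

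\subsection{Iteration}
We define minimal functions $u_i$ on $B_{8^{1-i}}$. Write $\tilde u_i(x):=8^iu_i(8^{-i}x)$, and let $h_i$ be the supremum of $|y-\tilde u_i(x)|$ on $\spt(T^i)\cap\bC_8$. It is positive because $0$ is singular. Fix $\alpha$ so that $8\alpha^\delta\leq8^{-3/\gamma}$.
\begin{itemize}
\item If $i\notin\cJ$, we let $u_{i+1}$ be the restriction of $u_i$. Then $h_{i+1}\leq8h_i$.
\item If $i\in\cJ$, we apply Theorem \ref{t:decay} to $T^i$ and $\tilde u_i$, and obtain $u_{i+1}$ by scaling back the centered function. Then $h_{i+1}\leq8\alpha h_i$.
\end{itemize}
As long as the construction can be carried on, \eqref{e:pliss} and \eqref{e:center} give
\[
h_i^\gamma\leq8^{-3i}\kappa_*^\gamma,\qquad\|u_{i+1}-u_i\|_{C^3}\leq C8^{2i}h_i^\gamma\leq C8^{-i}\kappa_*^\gamma .
\]
Hence $\|u_i\|_{C^3}\leq C\kappa_*^\gamma$. Since $0\in\spt(T)$, we have $|\tilde u_i(0)|\leq h_i$, and so $\|\tilde u_i\|_{C^3}\leq C\kappa_*^\gamma$ as well. If $\kappa_*$ is small enough, the hypotheses of Theorem \ref{t:decay} are therefore met at every $i\in\cJ$, and $\|u_i\|_{C^3}\leq\kappa_0/2$ for all $i$.

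\subsection{Infinite order of contact}
The slopes $Du_i(0)$ converge, so $\tilde u_i$ converges in $C^3(B_8)$ to a linear map. This map is zero, because a subsequence of $T^i$ converges to $Q\cur{\R^m}$. Consequently $|Du_i(0)|\leq C8^{-i}\kappa_*^\gamma$, and $|y|\leq C8^{-2i}\kappa_*^\gamma$ on $\spt(T)\cap\bC_{8^{1-i}}$. For small $\kappa_*$ this proves \eqref{e:tangent}.

We now know that $T^i$ and $\tilde u_i$ satisfy Assumption \ref{a:flat} with $\kappa,h\to0$. The centered function does not depend on $\alpha$, so Theorem \ref{t:decay} shows that $h_{i+1}/h_i\to0$ as $i\to\infty$ in $\cJ$. For the other indices this ratio is at most $8$. By \eqref{e:pliss}, $h_i=O(8^{-ki})$ for every $k$. Thus $\bh(r)=O(r^k)$ for every $k$, and Theorem \ref{t:uc} gives $0\in\reg(T)$. This contradicts $0\in\cS$.\qed

\appendix

\section{Two elementary lemmas}

\begin{proof}[Proof of Lemma \ref{l:lip}]
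Let $K$ be the set of $x\in B_3$ such that $\be(R,\bC_\rho(x))\leq E^{2\beta}|B_\rho|$ for all $\rho\leq1$. By Vitali's lemma, $|B_3\setminus K|\leq CE^{1-2\beta}$. For $x\in K$ we have $\|R\|(\bC_\rho(x))\leq(Q'+E^{2\beta})|B_\rho|$. Hence the slice over almost every $x\in K$ has mass less than $Q'+1$. Its total multiplicity is $Q'$, so it is an element $f(x)$ of $\cA_{Q'}(\mathbb D)$.

Let $\Lip(\psi)\leq1$. By \eqref{e:bv} and Cauchy--Schwarz, $|D\Phi_\psi|(B_4)\leq CE^{1/2}$, and $|D\Phi_\psi|(B_\rho(x))\leq CE^\beta\rho^m$ for $x\in K$ and $\rho\leq1$. Summing the Poincar\'e inequality over dyadic radii, we see that $\Phi_\psi$ is $CE^\beta$-Lipschitz on its Lebesgue points in $K$. Let $\psi$ range in a countable dense family, and remove a null set from $K$. By Kantorovich duality,
\[
\cG(f(x),f(x'))\leq\sup_\psi|\Phi_\psi(x)-\Phi_\psi(x')|\leq CE^\beta|x-x'|\qquad\text{for }x,x'\in K .
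\]
We extend $f$ to $B_3$ by (F2) and project its values onto $\mathbb D$.

Over $K$, almost all slices of $R-\bG_f$ vanish. By the area formula, $dx$ then vanishes on almost all of its tangent planes there, which means that $\bG_f=R\res\{\nu_0\neq0\}$ over $K$. The remaining part of $R\res\bC_3$ has mass at most $Q'|B_3\setminus K|+2E$, and that of $\bG_f$ at most $C|B_3\setminus K|$. Finally, $\int_K|Df|^2\leq CE$ by the area formula, and $\int_{B_3\setminus K}|Df|^2\leq CE^{2\beta}E^{1-2\beta}$.
\end{proof}

The last lemma is a tree-counting argument, of the kind familiar from dimension estimates for mean porous sets.

\begin{lemma}\label{l:scales}
Let $\cS\subset\R^N$ and $\dim_H\cS>s>0$. There are $q\in\cS$ and $\eta>0$ such that the set of $j\in\N$ with $\cH^s_\infty(\cS\cap\bB_{8^{-j}}(q))\geq\eta\,8^{-js}$ has positive lower density.
\end{lemma}

\begin{proof}
We may assume $\cS\subset[0,1[^N$. We use half-open $8$-adic cubes $U$, with side $\ell(U)$. Call $U$ \emph{thin} if $\cS\cap U$ can be covered by disjoint proper subcubes $U_i$ with $\sum_i\ell(U_i)^s\leq\ell(U)^s$, and \emph{thick} otherwise. A thick cube satisfies $\cH^s_\infty(\cS\cap U)\geq c\,\ell(U)^s$. It is thus enough to find a point of $\cS$ which lies in thick cubes for a set of generations of positive lower density.

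We build a tree with root $[0,1[^N$. The children of a thin cube are the $U_i$ above, and those of a thick cube are its $8^N$ subcubes of the next generation. Give a cube $U$ of the tree the weight $\ell(U)^s8^{-Nk(U)}$, where $k(U)$ is the number of its thick strict ancestors. The weights of the children add up to at most the weight of the parent. Hence every disjoint family of cubes of the tree has total weight at most $1$.

Fix $\delta>0$ with $s+N\delta<\dim_H\cS$, and suppose that the lower density is zero at every $q\in\cS$. For arbitrarily large $j$, at most $\delta j$ of the cubes of generation less than $j$ which contain $q$ are thick. The first cube $U\ni q$ of the tree with generation at least $j$ then has $k(U)\leq\delta j$, so its weight is at least $\ell(U)^{s+N\delta}$. Taking the maximal such cubes below any given size, we cover $\cS$ with $\sum\ell(U)^{s+N\delta}\leq1$. This contradicts the choice of $\delta$.
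\end{proof}

\end{document}
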